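\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\Hl}{H_{\mathrm{loc}}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Absence of Ballistic Transport in the Holstein Model]{Phonon Walls and the Absence of Ballistic Transport in the Holstein Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the electron in the Holstein model is not ballistic at any positive temperature. The electron hops on $\Z^d$ and is coupled linearly, with finite range, to oscillators of a single frequency. In every dimension and for every nonzero coupling, its asymptotic velocity vanishes for almost every thermal configuration, its mean square displacement is $o(t^2)$, and its Drude weight is zero. The Hamiltonian is translation invariant, no parameter is small, and the free phonon correlations do not decay in time. The proof has two parts. First, a layer of highly excited oscillators acts as an impenetrable wall. Second, creating such a wall has almost no effect on the asymptotic velocity far in front of it. Conservation of the current then forces the velocity to vanish.
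\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An electron in a rigid periodic crystal moves ballistically \cite{AK}. At positive temperature, lattice vibrations are expected to destroy this motion even if the crystal has no impurities. Can this be derived from the Schr\"odinger equation of the electron and the lattice, at fixed values of the parameters? We show that it can for the Holstein model.

Holstein's molecular crystal \cite{Holstein} is the standard lattice model of a polaron. Each site carries a harmonic oscillator, all oscillators have the same frequency, and the electron displaces the oscillator at its own site. At zero temperature the dressed electron forms a band and its mobility is infinite, see, e.g., \cite{FT}. At positive temperature, numerical studies indicate a finite mobility and a crossover from ballistic to diffusive spreading \cite{Mishchenko,Jankovic}, although finiteness of the mobility is a delicate question even numerically \cite{LYS}.

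Rigorous results at infinite time concern environments that lose memory. Diffusion is known for potentials driven by Markov processes \cite{KS} and for Lindblad dynamics \cite{FS}. For Hamiltonian dynamics it was proved by De Roeck, Fr\"ohlich and Pizzo \cite{DFP} with an infinite reservoir at each site, and by De Roeck and Fr\"ohlich \cite{DF} and De Roeck and Kupiainen \cite{DK} for a heavy particle in a dispersive Bose field, in dimensions $d\geq4$ and $d\geq3$, respectively. These three works require weak coupling and integrable decay in time of the bath correlations. The Boltzmann equation for an electron in a phonon field was derived in \cite{Erdos}, in a limit where the coupling tends to zero.

The Holstein model lies outside this class, since its free phonon correlations are periodic in time. Mavi and Schenker \cite{MS} proved localization bounds for it after adding a random potential, at small hopping and zero energy density. Ishii and Sanatani \cite{IS} recently showed that the model has no nontrivial local conserved quantities. This does not exclude ballistic motion, which could be protected by a nonlocal one. We are not aware of an earlier proof that improves on the trivial bound $O(t^2)$ for the mean square displacement of the translation invariant model at positive temperature, for any choice of its parameters.

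Our first main result, Theorem \ref{thm:velocity}, gives zero velocity and the bound $o(t^2)$ in all dimensions, at all positive temperatures, and for all nonzero couplings. The second, Theorem \ref{thm:drude}, states that the Drude weight vanishes. We do not obtain a rate, and diffusion remains open.

The mechanism is a bottleneck supplied by the phonons. An oscillator with $A$ quanta detunes its site by an amount of order $\sqrt A$, so a layer of such oscillators is almost impenetrable for large $A$. In one dimension, barriers are a familiar tool. They rule out absolutely continuous spectrum \cite{SS}, and almost reflecting sites suppress the velocity of quantum walks \cite{AJS,AJO}. As in \cite{AJO}, we control the velocity by comparing a conserved current at different cuts.

Two difficulties arise here. In dimensions $d\geq2$ a current can flow around a finite wall. Moreover, the electron can erode the wall, so a comparison that is uniform in time is needed. Both are resolved by a scattering estimate in the style of Rosenblum and Pearson \cite{Rosenblum,Pearson}. Since the projection onto one lattice site has infinite rank, we work with a semifinite trace. The Kato--Rosenblum theorem is then available only on a subspace that can be smaller than the absolutely continuous one \cite{LSSW}, and we have to show that all ballistic states have the required smoothness.

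Section \ref{sec:model} contains the model and the main results. Section \ref{sec:trace} constructs the trace and the asymptotic velocity. In Section \ref{sec:walls} we build the walls and deduce the main results from the scattering estimate, which is proved in Section \ref{sec:remote}. Local trace bounds are deferred to Appendix \ref{sec:appendix}.

\section{The model and main results}\label{sec:model}

\subsection{The Holstein setup}
Fix a dimension $d\geq1$, a frequency $\omega>0$, an inverse temperature $\beta\in(0,\infty)$, and a finitely supported function $g:\Z^d\to\R$ that is not identically zero. Holstein's original model is the case $\supp g=\{0\}$.

Put $q:=e^{-\beta\omega}$. The thermal state of the phonons is the mixture of the occupation number configurations $m\in\Omega:=\N_0^{\Z^d}$ with respect to the product measure $\PP$ given by
\begin{equation}
\PP(m_y=k)=(1-q)q^k,\qquad k\in\N_0 .
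\end{equation}
Let $[m]$ be the set of configurations that differ from $m$ at finitely many sites, and let
\begin{equation}
\cH_m:=\ell^2(\Z^d)\otimes\ell^2([m]),
\end{equation}
with standard basis $|x,m'\rangle$. We use the following operators.
\begin{enumerate}[(i)]
\item The electron has position $X=(X_1,\ldots,X_d)$ and hopping operator $h:=-\sum_{|x-y|=1}|x\rangle\langle y|$. We write $n_x:=|x\rangle\langle x|$ and $n_W:=\sum_{x\in W}n_x$ for $W\subset\Z^d$.
\item The phonon annihilation operators are $a_y|m'\rangle:=\sqrt{m'_y}\,|m'-\delta_y\rangle$. The phonon number is counted relative to $m$, that is, $N|m'\rangle:=\sum_y(m'_y-m_y)|m'\rangle$.
\end{enumerate}
The Hamiltonian on $\cH_m$ is
\begin{equation}\label{def:H}
H_m:=h+\Hl,\qquad \Hl:=\omega N+\sum_{x,y\in\Z^d}g(x-y)\,n_x\,(a_y+a_y^*).
\end{equation}
On $\Ran n_x$, the operator $\Hl$ is the sum of finitely many displaced oscillators and a diagonal operator in the remaining ones. Since $\|h\|\leq2d$, the operator $H_m$ is essentially self-adjoint on the span of the basis vectors.

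We define the maximal velocity by
\begin{equation}
v(H_m):=\sup_{\substack{\psi\in D(|X|)\\ \|\psi\|=1}}\limsup_{t\to\infty}\frac1t\left\||X|e^{-itH_m}\psi\right\|.
\end{equation}
If the electron starts in a normalized state $\varphi\in\ell^2(\Z^d)$ with $|X|\varphi\in\ell^2(\Z^d)$ and the phonons are thermal, the mean square displacement is
\begin{equation}
M_\varphi(t):=\EE\left\||X|e^{-itH_m}(\varphi\otimes|m\rangle)\right\|^2 .
\end{equation}

\subsection{Vanishing of the velocity}

\begin{theorem}\label{thm:velocity}
For all $d$, $\omega$, $\beta$ and $g$ as above,
\begin{equation}
v(H_m)=0\quad\text{for $\PP$-almost every }m .
\end{equation}
Moreover, $M_\varphi(t)/t^2\to0$ as $t\to\infty$ for every $\varphi$ as above.
\end{theorem}

The proof is given in Section \ref{sec:walls}. We first comment on the statement.
\begin{enumerate}[(A)]\itemsep0.15cm
\item No time average is taken, and the exceptional set of configurations does not depend on the initial vector $\psi$.
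\item The assumption $g\not\equiv0$ is used only to construct the walls, in Section \ref{sec:walls}. The assumption $\beta<\infty$ enters through the trace of Section \ref{sec:trace}, which exists because adding phonons changes $\PP$ by a nonzero factor.
\item Replacing the reference configuration $m$ by another element of $[m]$ shifts $H_m$ by a multiple of $\omega$. Hence $e^{2\pi iH_m/\omega}$ is a well defined, translation invariant, conserved observable. One should therefore not expect return to equilibrium in this model, and we use no property of that kind.
\item The theorem does not exclude superdiffusive growth such as $M_\varphi(t)\sim t^{3/2}$.
\end{enumerate}

\subsection{The Drude weight}
The current in the first coordinate direction is
\begin{equation}
j:=i[h,X_1]=\sum_{x\in\Z^d}j_x,\qquad j_x:=i\bigl(|x\rangle\langle x-e_1|-|x-e_1\rangle\langle x|\bigr),\qquad\|j\|\leq2 .
\end{equation}
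Let $\Phi_m:=e^{-\beta H_m/2}|0,m\rangle$. By \eqref{eq:FK} below, this vector exists almost surely and $\EE\|\Phi_m\|^2<\infty$. The equilibrium current correlation of the coupled system is
\begin{equation}\label{def:C}
\mathcal C(t):=\frac{\EE\langle\Phi_m,e^{itH_m}je^{-itH_m}j\,\Phi_m\rangle}{\EE\|\Phi_m\|^2}.
\end{equation}
On a finite torus, this expression is the Gibbs correlation function written in the basis $|x,m\rangle$. On $\Z^d$ we take it as the definition.

\begin{theorem}\label{thm:drude}
Under the assumptions of Theorem \ref{thm:velocity}, the Drude weight vanishes:
\begin{equation}
\lim_{t\to\infty}\frac\beta t\int_0^t\mathcal C(s)\,ds=0 .
\end{equation}
\end{theorem}

\section{The trace and the asymptotic velocity}\label{sec:trace}

This section sets up the framework for both theorems. Its outcome is an asymptotic velocity that is the same in the distant past and in the distant future.

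\subsection{The extended configuration space}
Adding a phonon multiplies $\PP$ by $q$. We compensate for this factor by Maharam's extension \cite{Maharam}. On the set of pairs $\xi=(m,k)\in\Omega\times\Z$, let
\begin{equation}
\mu:=\PP\otimes\sum_{k\in\Z}q^{-k}\delta_k .
\end{equation}
The injections $(m,k)\mapsto(m+\delta_y,k+1)$ preserve $\mu$. Let $[\xi]$ denote the classes of the equivalence relation they generate, and put
\begin{equation}
\cH_\xi:=\ell^2(\Z^d)\otimes\ell^2([\xi]),\qquad\cH:=\int^\oplus\cH_\xi\,d\mu(\xi).
\end{equation}
On $\cH_\xi$, let $N$ be multiplication by the coordinate $k$, and let $a_y$ lower both $m_y$ and $k$. Formula \eqref{def:H} then defines an operator $H_\xi$ that depends only on $[\xi]$, and $H_{(m,k)}$ is a copy of $H_m+\omega k$. We write $H$ for the direct integral of the $H_\xi$ and $\alpha_t(B):=e^{itH}Be^{-itH}$.

Let $\cM$ be the von Neumann algebra of bounded measurable fields $B=(B_\xi)$ for which $B_\xi$ depends only on $[\xi]$, see \cite{FM}. It contains $h$, $n_x$, $e^{itH}$ and the isometries
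\begin{equation}
S_y|x,(m,k)\rangle:=|x,(m+\delta_y,k+1)\rangle .
\end{equation}
Translating the electron and the phonons together gives automorphisms $\sigma_y$ of $\cM$, with $\sigma_y(n_x)=n_{x+y}$ and $\sigma_y(e^{itH})=e^{itH}$. Let $\Pi_l:=\{x\in\Z^d:x_1=l\}$. We denote by $\cM_\perp$ the subalgebra fixed by all $\sigma_y$ with $y\in\Pi_0$, and by $\cM_0$ the subalgebra fixed by all $\sigma_y$.

For $B\geq0$ in $\cM$, define
\begin{equation}
\tau(B):=\sum_{x\in\Z^d}\int\langle x,\xi|B_\xi|x,\xi\rangle\,d\mu(\xi).
\end{equation}
The trace per unit area $\tau_\perp$ on $\cM_\perp$ and the trace per unit volume $\tau_0$ on $\cM_0$ are defined by the same formula, with $x$ restricted to $\Z e_1$ and to $\{0\}$, respectively. Because $\mu$ is invariant under the equivalence relation and under translations, all three are faithful normal semifinite traces. The trace $\tau$ is translation invariant, and so is $\tau_\perp$. We write $\|\cdot\|_p$ and $\|\cdot\|_{p,\perp}$ for the $L^p$ norms of $\tau$ and $\tau_\perp$.

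Besides H\"older's inequality, we use three standard facts about such traces, see \cite[Chap.~V]{Takesaki}. Weak and strong convergence refer to the operator topologies on $\cH$.
\begin{enumerate}[(T1)]
\item On bounded sets, $B\mapsto\tau(BT)$ is weakly continuous for $T\in L^1$, and $B\mapsto\|BY\|_2$ is weakly lower semicontinuous for $Y\in L^2$.
\item A bounded sequence that converges in $L^2$ converges strongly.
\item A closed subspace of $L^2$ that is invariant under right multiplication by the algebra has the form $PL^2$ for a unique projection $P$ in the algebra.
\end{enumerate}

For a finite, possibly empty, set $W\subset\Z^d$, the Hamiltonian with a hard obstacle at $W$ is
\begin{equation}
H^W:=(1-n_W)h(1-n_W)+\Hl .
\end{equation}
The following lemma is proved in Appendix \ref{sec:appendix}.

\begin{lemma}\label{lem:local}
\begin{enumerate}[(i)]
\item For each $K>0$, the norm $\|1_{[-K,K]}(H^W)n_x\|_1$ is bounded uniformly in $W$ and $x$.
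\item If $\dist(0,W)\to\infty$, then $e^{itH^W}\to e^{itH}$ strongly for each $t$, and $\|(f(H^W)-f(H))n_x\|_2\to0$ for each $x$ and each $f\in C_c(\R)$.
\end{enumerate}
\end{lemma}

From now on $K>0$ is arbitrary but fixed, and
\begin{equation}
E:=1_{[-K,K]}(H).
\end{equation}
By Lemma \ref{lem:local}, $En_x$ lies in $L^1(\tau)\cap L^2(\tau)$, and $\tau_0(E)<\infty$. If $b$ is a finite linear combination of the operators $|x\rangle\langle x'|$, then
\begin{equation}\label{eq:unfold}
\tau(BEbE)=\tau_\perp\Bigl(BE\sum_{y\in\Pi_0}\sigma_y(b)\,E\Bigr),\qquad B\in\cM_\perp .
\end{equation}
For $B,b\geq0$ this follows by writing out the trace of $B^{1/2}E\sigma_y(b)EB^{1/2}$ and translating by $-y$. The general case follows by linearity. The same identity holds with $\Z^d,\cM_0,\tau_0$ in place of $\Pi_0,\cM_\perp,\tau_\perp$.

\subsection{The asymptotic velocity}
Since $j$ is bounded, $e^{itH}$ preserves $D(X_1)$, and on this domain
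\begin{equation}\label{eq:heisenberg}
e^{itH}X_1e^{-itH}=X_1+t\bar j_t,\qquad\bar j_t:=\frac1t\int_0^t\alpha_s(j)\,ds .
\end{equation}

\begin{lemma}\label{lem:Q}
The strong limits of $\bar j_t$ as $t\to+\infty$ and as $t\to-\infty$ exist and are equal. The limit $Q\in\cM_0$ is self-adjoint, commutes with $H$, and satisfies $\|Q\|\leq2$. If $B\in\cM_0$ commutes with $H$, then
\begin{equation}\label{eq:current-Q}
\tau(BEj_0E)=\tau_0(BEQ).
\end{equation}
\end{lemma}

\begin{proof}
The maps $\alpha_t$ form a strongly continuous unitary group on $L^2(\tau_0)$, and $jE\in L^2(\tau_0)$. By the mean ergodic theorem, in both time directions $\bar j_tE$ converges to the projection of $jE$ onto the invariant vectors. The convergence is strong by (T2). Since $K$ is arbitrary and $\|\bar j_t\|\leq2$, this gives $Q$ with the stated properties. Finally, $\tau(BEj_0E)=\tau_0(BEj)$ by \eqref{eq:unfold}, and this equals $\tau_0(BE\bar j_t)$ for every $t\neq0$.
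\end{proof}

\section{Phonon walls and the conserved current}\label{sec:walls}

Here we prove that $Q=0$ and deduce Theorems \ref{thm:velocity} and \ref{thm:drude}. The two ingredients are stated first. They are proved in Sections \ref{sec:wall-proof} and \ref{sec:remote}.

\subsection{Creating a wall}
Choose $z\in\supp g$ with minimal first coordinate, and let $r:=\max\{x_1-z_1:x\in\supp g\}$. For $L\in\N$, define
\begin{equation}
\Sigma_L:=\{-L^2,\ldots,L^2\}^{d-1},\qquad O_L:=(\{0\}\times\Sigma_L)-z,\qquad W_L:=O_L+\supp g .
\end{equation}
For $d=1$, the cross section $\Sigma_L$ is a single point. We will excite the oscillators in $O_L$. The wall $W_L$ is the set of sites at which the electron is coupled to one of them, and
\begin{equation}\label{eq:geometry}
\{0\}\times\Sigma_L\subset W_L\subset\{0\leq x_1\leq r\}.
\end{equation}
The box in front of the wall is
\begin{equation}
\Lambda_L:=\{-L,\ldots,-1\}\times\Sigma_L .
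\end{equation}
We abbreviate $W=W_L$, and write $W^+$ for the union of $W$ and its nearest neighbors.

For $A\in\N$, let
\begin{equation}
J=J_{L,A}:=S^A(1-n_W),\qquad S:=\prod_{y\in O_L}S_y,\qquad\lambda:=\omega A|O_L| .
\end{equation}
Thus $J$ adds $A$ quanta to each oscillator in $O_L$ when the electron is outside the wall. On $\Ran(1-n_W)$ these oscillators are free, so $\Hl J=J(\Hl+\lambda)$. Hence $J$ preserves $D(H)$, and
\begin{equation}\label{eq:J}
HJ-JH=\lambda J+V,\qquad V:=-S^A[h,n_W]=Vn_{W^+},\qquad\|V\|\leq4d .
\end{equation}
Moreover, $J$ commutes with $X_1$, and $J^*J=1-n_W$.

The first ingredient says that, over a fixed time, the excited oscillators act as a hard obstacle.

\begin{lemma}\label{lem:wall}
For fixed $L$ and $t$,
\begin{equation}
e^{-it(H-\lambda)}J-Je^{-itH^W}\longrightarrow0\quad\text{strongly as }A\to\infty .
\end{equation}
\end{lemma}

The second says that the wall has almost no effect on the asymptotic velocity of the ballistic states in $\Lambda_L$, however large $A$ is.

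\begin{theorem}\label{thm:remote}
We have
\begin{equation}
\lim_{L\to\infty}\ \sup_{A\in\N}\ \frac1{|\Lambda_L|}\left\|(J^*QJ-Q)\,QE\,n_{\Lambda_L}\right\|_2^2=0 .
\end{equation}
\end{theorem}

The reason is that a state with $Q<0$ moves away from the wall in the future, while a state with $Q>0$ moves away from it in the past. By Lemma \ref{lem:Q}, either time direction may be used to compute $Q$.

\subsection{The current balance}\label{sec:balance}
Let $Q_L$ be a weak limit point of $J^*QJ$ as $A\to\infty$. Then $\|Q_L\|\leq2$. Since $Q$ commutes with $H$, Lemma \ref{lem:wall} shows that $Q_L$ commutes with $H^{W_L}$. Passing to a subsequence in $L$, we may assume that the weak limit
\begin{equation}
\bar Q:=\lim_{L\to\infty}\frac1{|\Lambda_L|}\sum_{x\in\Lambda_L}\sigma_{-x}(Q_L)
\end{equation}
exists. All side lengths of $\Lambda_L$ tend to infinity, so $\bar Q\in\cM_0$.

The operator $\sigma_{-x}(Q_L)$ commutes with $H^{W_L-x}$, and
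\begin{equation}\label{eq:far}
\dist(0,W_L-x)\geq|x_1|\geq\sqrt L
\end{equation}
for all but a vanishing fraction of the points $x\in\Lambda_L$. Hence $\bar Q$ commutes with $H$, by Lemma \ref{lem:local}(ii). By (T1), convexity and Theorem \ref{thm:remote},
\begin{equation}
\|(\bar Q-Q)QEn_0\|_2^2\leq\liminf_{L\to\infty}\frac1{|\Lambda_L|}\sum_{x\in\Lambda_L}\|(Q_L-Q)QEn_x\|_2^2=0 .
\end{equation}
Translation invariance now gives
\begin{equation}\label{eq:same}
\bar QQE=Q^2E .
\end{equation}

Next we show that $\bar Q$ carries no current. Let $u(x):=x_1+L+1$ on $\Lambda_L$ and $u(x):=0$ elsewhere. By \eqref{eq:geometry}, the bonds between $\Lambda_L$ and $\Pi_0$ are absent from $H^W$. All other bonds that meet $\Lambda_L$ are present. Therefore
\begin{equation}\label{eq:ramp}
i[H^W,u(X)]=\sum_{x\in\Lambda_L}j_x+\mathrm{Side},
\end{equation}
where $\mathrm{Side}$ is a sum of currents through the bonds leaving $\Lambda_L$ in the directions $\pm e_2,\ldots,\pm e_d$. There are $2(d-1)|\Lambda_L|/(2L^2+1)$ such bonds, and their coefficients have modulus at most $L$.

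Let $f$ be real, continuous and supported in $[-K,K]$. The operator $f(H^W)u(X)f(H^W)$ lies in $L^1(\tau)$, and $Q_L$ commutes with $H^W$. By cyclicity,
\begin{equation}
\tau\bigl(Q_Lf(H^W)\,i[H^W,u(X)]\,f(H^W)\bigr)=0 .
\end{equation}
By Lemma \ref{lem:local}(i), the contribution of $\mathrm{Side}$ is $O(|\Lambda_L|/L)$. Thus \eqref{eq:ramp} gives
\begin{equation}
\frac1{|\Lambda_L|}\sum_{x\in\Lambda_L}\tau\bigl(\sigma_{-x}(Q_L)\,f(H^{W-x})\,j_0\,f(H^{W-x})\bigr)=O(1/L).
\end{equation}
The summands are uniformly bounded. For $x$ satisfying \eqref{eq:far}, Lemma \ref{lem:local}(ii) allows us to replace $H^{W-x}$ by $H$ with an error that tends to zero. In the limit we obtain $\tau(\bar Qf(H)j_0f(H))=0$. Applying \eqref{eq:current-Q} with $B=f(H)\bar Qf(H)$, and then \eqref{eq:same}, we find
\begin{equation}
0=\tau_0\bigl(f(H)\bar QQf(H)\bigr)=\tau_0\bigl(f(H)Q^2f(H)\bigr).
\end{equation}
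Since $\tau_0$ is faithful and $K$ and $f$ are arbitrary,
\begin{equation}\label{eq:Q=0}
Q=0 .
\end{equation}

\subsection{Proofs of Theorems \ref{thm:velocity} and \ref{thm:drude}}
To pass from $\cH$ to individual fibers we use Lance's ergodic theorem \cite{Lance}. It states the following. Let $\alpha$ be an automorphism of a von Neumann algebra that preserves a faithful normal state $\phi$, and let $b$ be an element of the algebra. Then there is an element $\hat b$ such that, for every $\varepsilon>0$, some projection $p$ satisfies $\phi(p)>1-\varepsilon$ and
\begin{equation}
\lim_{n\to\infty}\Bigl\|\Bigl(\frac1n\sum_{k=0}^{n-1}\alpha^k(b)-\hat b\Bigr)p\Bigr\|=0 .
\end{equation}

Take $K$ so large that $E\neq0$, and apply this to $E\cM_0E$ with $\phi=\tau_0/\tau_0(E)$, $\alpha=\alpha_1$ and $b=E\bar j_1E$. The averages are $E\bar j_nE$. They tend to zero strongly by \eqref{eq:Q=0}, so $\hat bp=0$. We obtain projections $p_1,p_2,\ldots$ with supremum $E$ such that $\|E\bar j_np_\nu\|\to0$ for each $\nu$. The norm of a field is the essential supremum of its fiber norms. Hence, for almost every $\xi$,
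\begin{equation}\label{eq:fiber}
(E\bar j_nE)_\xi\longrightarrow0\quad\text{strongly on }\cH_\xi ,
\end{equation}
simultaneously for all $K\in\N$.

Fix such a $\xi$ and let $\psi\in\cH_\xi$ have bounded spectral support for $H_\xi$. Since $i[H,\bar j_n]=(\alpha_n(j)-j)/n$, we have $\sup_n\|H_\xi\bar j_n\psi\|<\infty$. The component of $\bar j_n\psi$ outside $\Ran E_\xi$ is therefore $O(1/K)$, uniformly in $n$. Together with \eqref{eq:fiber}, this gives $\bar j_n\psi\to0$. Such vectors $\psi$ are dense, and $\|\bar j_t-\bar j_{\lfloor t\rfloor}\|\leq4/t$. Restricting to $k=0$, where $\mu=\PP$, we conclude that
\begin{equation}\label{eq:as}
\bar j_t\longrightarrow0\quad\text{strongly on $\cH_m$ as $t\to\infty$, for $\PP$-almost every }m .
\end{equation}

By \eqref{eq:heisenberg},
\begin{equation}
\frac1t\|X_1e^{-itH_m}\psi\|\leq\frac1t\|X_1\psi\|+\|\bar j_t\psi\| .
\end{equation}
The other coordinates are treated by relabeling the axes. This proves that $v(H_m)=0$ almost surely. Since $\|\bar j_t\|\leq2$, dominated convergence gives $M_\varphi(t)=o(t^2)$. Finally, the time average of the numerator in \eqref{def:C} is $\EE\langle\Phi_m,\bar j_t\,j\,\Phi_m\rangle$, which tends to zero by \eqref{eq:as} and dominated convergence. \qed

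\subsection{Proof of Lemma \ref{lem:wall}}\label{sec:wall-proof}
The operators are uniformly bounded, so it suffices to apply them to a basis vector $\psi$ in a fixed fiber. If $n_W\psi=\psi$, both terms vanish. Otherwise, put
\begin{equation}
\eta(s):=e^{-is(H-\lambda)}J\psi,\qquad\psi(s):=e^{-isH^W}\psi .
\end{equation}
Then $\eta(s)$ and $J\psi(s)$ are unit vectors that agree at $s=0$. Since $(H-\lambda)J-JH^W=S^An_Wh(1-n_W)$,
\begin{equation}
\langle\eta(t),J\psi(t)\rangle=1+i\int_0^t\langle\eta(s),S^An_Wh\psi(s)\rangle\,ds .
\end{equation}
The vector $\psi(s)$ does not depend on $A$. By density and dominated convergence, it remains to show that $\langle\eta(s),S^A\varphi\rangle\to0$ for each basis vector $\varphi=|x,\xi\rangle$ with $x\in W$.

Conservation of energy gives
\begin{equation}
\|(\Hl-\lambda)\eta(s)\|\leq2d+\|(H-\lambda)J\psi\|\leq4d+\|\Hl\psi\| ,
\end{equation}
uniformly in $A$. It is therefore enough to prove that
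\begin{equation}\label{eq:detuned}
\|(\Hl-\lambda-i)^{-1}S^A\varphi\|\longrightarrow0 .
\end{equation}
Consider a fixed moment of $A^{-1/2}(\Hl-\lambda)$ in the state $S^A\varphi$. It involves only basis vectors within a fixed number of steps of $S^A\varphi$. On these vectors, $\omega N-\lambda$ and the operators $a_y,a_y^*$ with $y\notin O_L$ are bounded uniformly in $A$. For $y\in O_L$, the nonzero matrix elements of $A^{-1/2}a_y$ tend to $1$. Hence the moments converge to those of
\begin{equation}
\sum_{y\in O_L}2g(x-y)\cos\vartheta_y ,
\end{equation}
where the angles $\vartheta_y$ are independent and uniform. This random variable is bounded, so the spectral measures converge weakly to its law. That law has no atom, because $x\in W$ means that one of the coefficients is nonzero. Thus the spectral measure of $\Hl-\lambda$ in the state $S^A\varphi$ gives vanishing mass to every bounded set. This proves \eqref{eq:detuned}. \qed

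\section{The velocity in front of a remote wall}\label{sec:remote}

This section proves Theorem \ref{thm:remote}. It uses only Section \ref{sec:trace}, the geometry of the wall, and the algebraic properties of $J$ recorded in and after \eqref{eq:J}.

\subsection{Smooth sources}
Call $Y\in\cM_\perp$ a \emph{smooth source} if $Y=EY$, $\|Y\|_{2,\perp}<\infty$, and
\begin{equation}
\sup_{b>0}\Bigl\|\int_{-b}^be^{-isH}YY^*e^{isH}\,ds\Bigr\|<\infty .
\end{equation}
The last condition says that $Y^*$ is $H$-smooth in the sense of Kato \cite{Kato}. Such a source, emitting at a constant rate, produces a beam of bounded density.

Let $P_+$ and $P_-$ be the spectral projections of $Q$ onto $(0,\infty)$ and $(-\infty,0)$. The next two lemmas are proved in Section \ref{sec:source-proofs}. The first says that the ballistic states are generated by smooth sources. The second says that the beam of a left-moving source disappears far to its right.

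\begin{lemma}\label{lem:dense}
The operator $QEn_{\Pi_0}$ is a limit of smooth sources in the norm $\|\cdot\|_{2,\perp}$.
\end{lemma}

\begin{lemma}\label{lem:beam}
Let $Y=P_-Y$ be a smooth source, and put
\begin{equation}
F:=\int_0^\infty e^{-isH}YY^*e^{isH}\,ds,\qquad F^l:=\sigma_{-le_1}(F).
\end{equation}
Then $L^{-1}\sum_{l=1}^LF^l\to0$ weakly as $L\to\infty$.
\end{lemma}

\subsection{A scattering estimate that is uniform in the wall}
Define
\begin{equation}
J_t:=e^{it(H-\lambda)}Je^{-itH},\qquad V_t:=e^{it(H-\lambda)}Ve^{-itH}.
\end{equation}
From \eqref{eq:J} we obtain
\begin{equation}\label{eq:Jt}
J_t=J+i\int_0^tV_s\,ds,\qquad[H,J^*J_t]=J^*V_t-V^*J_t .
\end{equation}
For a smooth source $Y$ and $1\leq l\leq L$, we move the source to the $l$th layer of $\Lambda_L$ by setting
\begin{equation}
Y^l:=\sigma_{-le_1}(Y)\,n_{\{-l\}\times\Sigma_L}\in L^2(\tau).
\end{equation}

\begin{lemma}\label{lem:scattering}
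Let $Y=P_-Y$ be a smooth source. There are numbers $\varepsilon_l\geq0$, independent of $L$ and $A$, such that $L^{-1}\sum_{l=1}^L\varepsilon_l\to0$ and
\begin{equation}
\sup_{t\geq0}\|(J_t-J)Y^l\|_2^2\leq2|\Sigma_L|\varepsilon_l,\qquad\|n_WY^l\|_2^2\leq|\Sigma_L|\varepsilon_l .
\end{equation}
\end{lemma}

\begin{proof}
We use the time translation argument of \cite{Rosenblum,Pearson}, arranged so that $J$ enters only through operator norms. Write $Y_s^l:=e^{-isH}Y^l$. For $0\leq a\leq b$, the operator $F_{a,b}:=\int_a^bY_s^l(Y_s^l)^*ds$ satisfies
\begin{equation}
0\leq F_{a,b}=EF_{a,b}E\leq F^l .
\end{equation}
Let $T_x:=(En_xE)^{1/2}$. It lies in $L^1(\tau)$ by Lemma \ref{lem:local}(i). H\"older's inequality gives
\begin{equation}
\|n_xF_{a,b}\|_1=\|T_xF_{a,b}\|_1\leq\|T_x^{1/2}\|_2\,\|T_x^{1/2}F_{a,b}\|_2\leq\bigl(\tau(T_0)\,\|F\|\,\tau(T_xF^l)\bigr)^{1/2}.
\end{equation}
The last trace depends on $x$ only through $x_1$, because $F^l\in\cM_\perp$. The set $W^+$ lies in $\{-1\leq x_1\leq r+1\}$ and has at most $(2d+1)|\supp g||\Sigma_L|$ points. Summing over it, we get
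\begin{equation}\label{eq:tail}
8d\,\|n_{W^+}F_{a,b}\|_1\leq|\Sigma_L|\varepsilon_l,\qquad\varepsilon_l:=c\Bigl(\sum_{\nu=-1}^{r+1}\tau(T_{\nu e_1}F^l)\Bigr)^{1/2},
\end{equation}
where $c$ does not depend on $l,L,A,a,b$. The averages of the $\varepsilon_l$ tend to zero by Lemma \ref{lem:beam}, (T1) and the Cauchy--Schwarz inequality.

Fix $t\geq0$ and let
\begin{equation}
G(s):=\tau\bigl((Y_s^l)^*(1-J^*J_t)Y_s^l\bigr).
\end{equation}
Since $Y^l=EY^l$, we may differentiate in $s$. By \eqref{eq:Jt},
\begin{equation}
G(0)-G(b)=i\,\tau\bigl((J^*V_t-V^*J_t)F_{0,b}\bigr).
\end{equation}
We have $V=Vn_{W^+}$ and $e^{-itH}F_{0,b}e^{itH}=F_{t,t+b}$. Hence \eqref{eq:tail} yields
\begin{equation}\label{eq:G}
|G(0)-G(b)|\leq4d\bigl(\|n_{W^+}F_{t,t+b}\|_1+\|F_{0,b}n_{W^+}\|_1\bigr)\leq|\Sigma_L|\varepsilon_l .
\end{equation}

To remove $G(b)$, put $w(s):=\|n_{W^+}Y_s^l\|_2$. Since $\int_0^bw^2=\tau(n_{W^+}F_{0,b})$, the bound \eqref{eq:tail} shows that $w\in L^2(0,\infty)$. From $1-J^*J_t=n_W-J^*(J_t-J)$ and \eqref{eq:Jt},
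\begin{equation}
|G(b)|\leq\|Y^l\|_2\Bigl(w(b)+4d\int_b^{b+t}w(s)\,ds\Bigr).
\end{equation}
This tends to zero along a sequence $b\to\infty$. Thus $|G(0)|\leq|\Sigma_L|\varepsilon_l$ by \eqref{eq:G}.

As $J$ and $J_t$ are contractions, $\|(J_t-J)Y^l\|_2^2\leq2\operatorname{Re}G(0)$. For $t=0$ we have $G(0)=\|n_WY^l\|_2^2$. This proves both bounds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:remote}]
Since $J$ commutes with $X_1$, the operator $J_t$ commutes with $e^{itH}X_1e^{-itH}$. We take matrix elements of this relation between vectors in $D(X_1)$, insert \eqref{eq:heisenberg}, and divide by $t$. Lemma \ref{lem:Q} then gives
\begin{equation}\label{eq:intertwine}
[Q,J_t]\longrightarrow0\quad\text{weakly as }t\to\pm\infty .
\end{equation}

Write $QE=P_-QE+P_+QE$. We start with the first term. Given $\delta>0$, take an approximant from Lemma \ref{lem:dense}, and multiply it by $P_-$ on the left and by $n_{\Pi_0}$ on the right. This gives a smooth source $Y=P_-Yn_{\Pi_0}$ with $\|(Y-P_-QE)n_0\|_2\leq\delta$. Using translation invariance and $\|J^*QJ-Q\|\leq4$, we obtain
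\begin{equation}\label{eq:approx}
\|(J^*QJ-Q)P_-QEn_{\Lambda_L}\|_2^2\leq32\delta^2|\Lambda_L|+2\sum_{l=1}^L\|(J^*QJ-Q)Y^l\|_2^2 .
\end{equation}
For every $t$,
\begin{equation}
J^*QJ-Q=J^*Q(J-J_t)+J^*(J_t-J)Q-n_WQ+J^*[Q,J_t].
\end{equation}
Letting $t\to+\infty$ and using \eqref{eq:intertwine} and (T1), we find
\begin{equation}
\|(J^*QJ-Q)Y^l\|_2\leq2\sup_{t\geq0}\|(J_t-J)Y^l\|_2+\sup_{t\geq0}\|(J_t-J)QY^l\|_2+\|n_WQY^l\|_2 .
\end{equation}
Lemma \ref{lem:scattering} applies to both $Y$ and $QY$, and $(QY)^l=QY^l$. The sum in \eqref{eq:approx} is therefore $o(L|\Sigma_L|)=o(|\Lambda_L|)$, uniformly in $A$. Since $\delta$ is arbitrary, this proves the claim for $P_-QE$.

For $P_+QE$ we reverse time, that is, we replace $H,j,\lambda,V$ by their negatives. Because the two limits in Lemma \ref{lem:Q} agree, this replaces $Q$ by $-Q$ and exchanges $P_+$ with $P_-$. The projection $E$, the class of smooth sources, and the identities \eqref{eq:current-Q} and \eqref{eq:J} are preserved. The same proof therefore applies.
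\end{proof}

\subsection{Proofs of Lemmas \ref{lem:dense} and \ref{lem:beam}}\label{sec:source-proofs}
Let $\chi_l:=n_{\{x_1\geq l\}}$. The current from $\Pi_{l-1}$ to $\Pi_l$ is
\begin{equation}
I_l:=i[H,\chi_l]=\sum_{x\in\Pi_l}j_x\in\cM_\perp .
\end{equation}

\begin{proof}[Proof of Lemma \ref{lem:dense}]
The smooth sources form a linear space that is invariant under right multiplication by $\cM_\perp$. By (T3), its closure is $PL^2(\tau_\perp)$ for a projection $P\leq E$. The space is also invariant under translations, and under left multiplication by $e^{itH}$ and $e^{itQ}$. Hence
\begin{equation}
R:=E-P
\end{equation}
lies in $\cM_0$ and commutes with $H$ and $Q$. It suffices to prove that $QR=0$, since then $QEn_{\Pi_0}=PQEn_{\Pi_0}$.

We show that $\Ran R$ carries no current, using approximate units whose commutators with $H$ have small trace norm. Such units go back to Voiculescu \cite{Voiculescu}. Let $\Pi:=\Pi_{-1}\cup\Pi_0$ and $\rho:=Rn_\Pi R$, so that $\tau_\perp(\rho)<\infty$. For $\kappa,s>0$, define
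\begin{equation}
\Theta_s:=\int_\R e^{-|t|/s}\alpha_t(\rho)\,dt,\qquad Z_s:=(1+\kappa\Theta_s)^{-1}.
\end{equation}
As $s\to\infty$, the operators $Z_s$ decrease strongly to some $Z\geq0$ that commutes with $R$. Comparing the weights in the integral gives
\begin{equation}
e^{-|t|/s}Z_s\leq\alpha_t(Z_s)\leq e^{|t|/s}Z_s ,
\end{equation}
so $Z$ also commutes with $H$. From $Z\leq Z_s$ we get $Z^{1/2}Z_s^{-1}Z^{1/2}\leq1$, and hence $Z^{1/2}\Theta_sZ^{1/2}\leq1/\kappa$ for all $s$. Thus $Z^{1/2}Rn_\Pi$ is a smooth source. Its range lies in both $\Ran P$ and $\Ran R$, so it vanishes. Since $I_0=I_0n_\Pi$, this implies
\begin{equation}\label{eq:IRZ}
I_0RZ=0 .
\end{equation}

Now $1-Z_s=R(1-Z_s)R$ lies in $L^1(\tau_\perp)$, and
\begin{equation}
i[H,1-Z_s]=\kappa Z_s\,i[H,\Theta_s]\,Z_s,\qquad i[H,\Theta_s]=\frac1s\int_\R\sgn(t)e^{-|t|/s}\alpha_t(\rho)\,dt .
\end{equation}
Therefore $\|[H,1-Z_s]\|_{1,\perp}\leq2\kappa\tau_\perp(\rho)$. The operator $H$ is bounded on $\Ran R$, so cyclicity gives
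\begin{equation}
\bigl|\tau_\perp\bigl(QRI_0R(1-Z_s)\bigr)\bigr|=\bigl|\tau_\perp\bigl(Q\chi_0\,[H,1-Z_s]\bigr)\bigr|\leq4\kappa\,\tau_\perp(\rho).
\end{equation}
Since $RI_0R\in L^1(\tau_\perp)$, we may let $s\to\infty$ and use \eqref{eq:IRZ}. Letting $\kappa\to0$ afterwards, we obtain $\tau_\perp(QRI_0R)=0$. By \eqref{eq:unfold} and \eqref{eq:current-Q}, this trace equals $\tau_0(RQ^2)$. Hence $QR=0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:beam}]
Let $\bar F$ be a weak limit point of the averages. Then $\bar F\in\cM_0$ and $0\leq\bar F=EP_-\bar FP_-E$. We have to show that $\bar F=0$. Write $Y_s:=e^{-isH}Y$.

For $t>0$, the operator $B:=F-\alpha_{-t}(F)=\int_0^tY_sY_s^*\,ds$ is positive and $\tau_\perp(B)<\infty$. Its averages $B_L:=L^{-1}\sum_{l=1}^L\sigma_{-le_1}(B)$ satisfy $\|B_L^{1/2}n_x\|_2^2\leq\tau_\perp(B)/L$ for every $x$. Thus $B_L\to0$ strongly by (T2), and $\bar F$ commutes with $H$.

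By \eqref{eq:unfold}, the current of the beam is
\begin{align}
\tau(F^lEj_0E)=\tau_\perp(FEI_lE)&=\lim_{b\to\infty}\int_0^b\frac{d}{ds}\|\chi_lY_s\|_{2,\perp}^2\,ds\notag\\
&\geq-\|\chi_lY\|_{2,\perp}^2 .
\end{align}
The right-hand side tends to zero as $l\to\infty$. Averaging over $l$ and using \eqref{eq:current-Q}, we obtain
\begin{equation}
0\leq\tau(\bar FEj_0E)=\tau_0(\bar FQ)=-\tau_0\bigl(|Q|^{1/2}\bar F|Q|^{1/2}\bigr).
\end{equation}
Hence $|Q|^{1/2}\bar F|Q|^{1/2}=0$. Since $|Q|^{1/2}P_-$ has dense range in $\Ran P_-$, it follows that $\bar F=0$.
\end{proof}

\appendix

\section{The local trace bounds}\label{sec:appendix}

We prove Lemma \ref{lem:local}. Let $H_m^W$ be the Hamiltonian with obstacle $W$ on $\cH_m$, and let $\bar n:=q/(1-q)$. The main estimate is that, for all $s>0$, $W$ and $x$,
\begin{equation}\label{eq:FK}
\EE\langle x,m|e^{-sH_m^W}|x,m\rangle\leq\exp\Bigl(2ds+(1+\bar ne^{\omega s})\,s^2\sum_yg(y)^2\Bigr).
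\end{equation}
The matrix element is understood as an integral with respect to the spectral measure.

To prove \eqref{eq:FK}, restrict the hopping to a finite box. As the box grows, these Hamiltonians converge in the strong resolvent sense, so their spectral measures converge weakly. By lower semicontinuity and Fatou's lemma, it suffices to treat a finite box. Only finitely many oscillators are then involved, and the Hamiltonian is bounded below on the corresponding subspace.

The Dyson expansion in the hopping expresses the matrix element as an integral over closed nearest neighbor paths $\gamma:[0,s]\to\Z^d$, with total weight at most $e^{2ds}$. Given $\gamma$, the oscillators are independent, and the one at $y$ feels the force $\theta_y(t):=g(\gamma(t)-y)$. Its imaginary time propagator in the interaction picture is $e^{c}e^{\zeta a_y^*}e^{\zeta'a_y}$, where $c,\zeta,\zeta'$ vanish at time $0$ and
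\begin{equation}
\dot\zeta=-\theta_ye^{\omega t},\qquad\dot\zeta'=-\theta_ye^{-\omega t},\qquad\dot c=\zeta\dot\zeta' .
\end{equation}
With $s_y:=\int_0^s|\theta_y|\,dt$, we have $|c|\leq s_y^2$ and $|\zeta\zeta'|\leq e^{\omega s}s_y^2$ at time $s$. The oscillator contributes the factor
\begin{equation}
\langle m_y|e^{c}e^{\zeta a_y^*}e^{\zeta'a_y}|m_y\rangle=e^c\sum_{\nu\geq0}\frac{(\zeta\zeta')^\nu}{\nu!}\binom{m_y}{\nu}.
\end{equation}
Since $\EE\binom{m_y}{\nu}=\bar n^\nu$, the expectation of its modulus is at most $\exp((1+\bar ne^{\omega s})s_y^2)$. Minkowski's inequality gives $\sum_ys_y^2\leq s^2\sum_yg(y)^2$, and \eqref{eq:FK} follows.

For part (i), let $\pi_k:=n_x1_{\{k\}}(N)$, so that $n_x=\sum_{k\in\Z}\pi_k$ and $\tau(\pi_k)=q^{-k}$. Then
\begin{equation}
\|1_{[-K,K]}(H^W)\pi_k\|_2^2=q^{-k}b_k,\qquad b_k:=\EE\left\|1_{[-K,K]}(H_m^W+\omega k)|x,m\rangle\right\|^2 .
\end{equation}
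We have $1_{[-K,K]}(\epsilon+\omega k)\leq e^{4\beta K}q^{4k}e^{-4\beta\epsilon}$ for all $\epsilon\in\R$. Thus \eqref{eq:FK} with $s=4\beta$ gives
\begin{equation}\label{eq:bk}
b_k\leq\min\{1,Cq^{4k}\},
\end{equation}
with $C$ independent of $W$, $x$ and $k$. By H\"older's inequality,
\begin{equation}
\|1_{[-K,K]}(H^W)n_x\|_1\leq\sum_{k\in\Z}\|1_{[-K,K]}(H^W)\pi_k\|_2\,\|\pi_k\|_2\leq\sum_{k\in\Z}\min\{q^{-k},C^{1/2}q^k\}<\infty .
\end{equation}

For part (ii), the operators $H^W-H$ are uniformly bounded and tend to zero strongly in each fiber as $\dist(0,W)\to\infty$. Hence $H^W\to H$ in the strong resolvent sense, which gives the first assertion. Moreover,
\begin{equation}
\|(f(H^W)-f(H))n_x\|_2^2=\sum_{k\in\Z}q^{-k}\,\EE\left\|\bigl(f(H_m^W+\omega k)-f(H_m+\omega k)\bigr)|x,m\rangle\right\|^2 .
\end{equation}
Each term tends to zero. The bound \eqref{eq:bk}, with $[-K,K]\supset\supp f$, provides a summable majorant. This completes the proof of Lemma \ref{lem:local}. \qed

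\end{document}
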